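\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calS}{\mathcal S}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{N}
\newcommand{\legendre}[2]{\genfrac{(}{)}{}{}{#1}{#2}}
\newcommand{\defi}[1]{\textsf{#1}}
\renewcommand{\theenumi}{\roman{enumi}}

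\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title{An elliptic surface whose rank does not jump on a positive proportion of fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G05; Secondary 11N45, 14J27}

\begin{abstract}
Zywina showed that the nonisotrivial elliptic curve $y^2=x(x^2-x+T)$, which has rank $0$ over $\QQ(T)$, has infinitely many specializations of rank $0$. We prove that at least $7.6\%$ of all specializations $t\in\QQ$, ordered by height, have rank $0$, and that at least $15.2\%$ have $2^\infty$-Selmer corank $1$. Descent by $2$-isogeny cannot show this, since one of its two Selmer groups is large for almost every $t$. We prove that, on an explicit set of positive density, the corank of the Cassels--Tate pairing on the large group is distributed as for a random alternating matrix.
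\end{abstract}

\maketitle

\section{Introduction}

Consider an elliptic curve $E$ over $\QQ(T)$ with nonconstant $j$-invariant, and write $r$ for the rank of $E(\QQ(T))$. Specializing a Weierstrass model gives an elliptic curve $E_t/\QQ$ for each $t\in\QQ$ outside a finite set. By Silverman \cite{Sil83}, only finitely many of these curves have rank below $r$. The other $t$ fall into the set $\calN(E)$, where the rank equals $r$, and the set $\calJ(E)$, where it is larger. We measure subsets of $\QQ$ by ordering rational numbers by height. The heuristic in \cite[\S4]{CP} leads to the following.

\begin{conj}\label{C:main}
Both $\calN(E)$ and $\calJ(E)$ have positive lower density.
\end{conj}

Zywina \cite{Zyw25a} found the first $E$ for which $\calN(E)$ is provably infinite. His specializations come from arithmetic progressions of three primes and have density $0$. Our main result concerns the same curve.

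\begin{thm}\label{T:main}
Let $E/\QQ(T)$ be the elliptic curve $y^2=x(x^2-x+T)$, or its quadratic twist by any nonzero rational number.
\begin{enumerate}
\item The set of $t\in\QQ$ for which $E_t(\QQ)$ has rank $0$ has lower density at least $0.076$. In particular $r=0$, and this set is $\calN(E)$.
\item The set of $t\in\QQ$ for which the $2^\infty$-Selmer group of $E_t$ has $\ZZ_2$-corank $1$ has lower density at least $0.152$.
\end{enumerate}
\end{thm}

The recent preprint \cite{OAI} proves that if an elliptic curve over $\QQ$ has a rational point of order $2$ and $2^\infty$-Selmer corank $0$ or $1$, then its rank and analytic rank equal that corank. We use it only for the next statement.

\begin{cor}
Granting the theorem of \cite{OAI}, the curves $E_t$ of Theorem~\ref{T:main} have rank $1$ for a set of $t$ of lower density at least $0.152$, and Conjecture~\ref{C:main} holds for $E$.
\end{cor}

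Theorem~\ref{T:main} comes from an exact distribution law. By a \defi{pair} we mean coprime integers $(a,c)$ with $ac(a+c)\neq0$. We always put
\[
b:=a+c,\qquad u:=a/b,\qquad u':=c/b=1-u.
\]
For a nonzero integer $k$, define the elliptic curve
\[
\calE_k(a,c)\colon\quad y^2=x(x^2-2kx+k^2u).
\]
It is $2$-isogenous to $\calE_{-2k}(c,a)$. The fiber of Zywina's curve at $t=u/4$ is $\calE_2(a,c)$.

Let $\omega(n)$ be the number of primes dividing $n$. Let $\calS$ be the set of pairs such that
\begin{itemize}
\item $\omega(a)>\omega(c)$, and
\item $|c|$ is a product of two integers that both exceed $|a|/P$, where $P$ is the largest prime factor of $a$.
\end{itemize}
A \defi{family} $\calF$ is given by a bounded convex set $\Omega\subseteq\RR^2$ with nonempty interior, an integer $M\geq1$, and a class in $(\ZZ/M\ZZ)^2$ that contains a pair. We let $\calF(H)$ be the set of pairs in $H\Omega$ that lie in this class. Finally, let
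\[
\pi_s:=\frac12\prod_{i\geq1}(1-2^{1-2i})\prod_{i=1}^s\frac{2}{2^i-1}\qquad(s\geq0)
\]
be the distribution of Heath-Brown \cite{HB} and Poonen--Rains \cite{PR}. Thus $\pi_0=0.2097\ldots$ and $\pi_1=2\pi_0$.

\begin{thm}\label{T:distribution}
There is an absolute constant $\sigma>0.364$ such that, for every nonzero integer $k$, every family $\calF$ and every $s\geq0$,
\[
\lim_{H\to\infty}\frac{|\{(a,c)\in\calF(H)\cap\calS:\ \dim_{\FF_2}\Sel_2(\calE_k(a,c)/\QQ)=s+1\}|}{|\calF(H)|}=\frac{\sigma}{2}\,\pi_s.
\]
The set $\calS$ itself has density $\sigma/2$ in every family.
\end{thm}

Here is the idea. The dimensions of the two isogeny Selmer groups differ by about $\omega(a)-\omega(c)$, which typically has size $\sqrt{\log\log H}$. So descent by $2$-isogeny proves rank $0$ only on a set of density $0$. We show that the smaller group is almost always generated by the torsion class. The $2$-Selmer group is then the kernel of the Cassels--Tate pairing on the larger group.

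Write $a=\pm AP$. The torsion class lets us remove $P$ from the support of the larger group. For fixed $A$ and $b$, each value of the pairing then becomes a multiplicative function of $c$ coming from a $2$-dimensional Artin representation. We need cancellation in this function over those $c$ for which $|b-c|/A$ is prime. The second condition defining $\calS$ makes the sum bilinear, and we get cancellation on average over $b$, even though the representation depends on $b$.

One expects ranks $0$ and $1$ each to have density exactly $1/2$. We do not prove this, nor that these densities exist. Our argument gives no distribution law outside $\calS$, and it does not reach the $4$-Selmer group.

\subsection{Some earlier results}

Caro and Pasten \cite{CP} showed that $\calN(E)$ is infinite for $y^2=x(x+1)(x+T)$ provided there are infinitely many Mersenne primes. After \cite{Zyw25a}, Zywina gave an example with $r=2$ in \cite{Zyw25b}, and examples with $0\leq r\leq4$ over every number field in \cite{Zyw26}. These papers all use fibers with a bounded number of bad primes.

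Far more is known for quadratic twists of a fixed curve. Heath-Brown \cite{HB} found the distribution of $2$-Selmer ranks for the congruent number curves by the method of moments, which we also use. Smith \cite{Smi25} determined the distribution of $2^\infty$-Selmer coranks in every quadratic twist family over $\QQ$. In such a family the Galois module $E_t[2]$ is constant, whereas in ours it varies with $t$. That isogeny Selmer groups are often large was shown by Klagsbrun and Lemke Oliver \cite{KLO}; see also \cite{CV,KS}.

Several of our steps adapt known ideas. Lemma~\ref{L:formula} is a form of R\'edei reciprocity, and the description of Cassels--Tate pairings by Frobenius elements appears for twists in \cite{Smi16}. The use of zero density estimates in place of the Riemann hypothesis for families of Artin representations follows \cite{PTW}. The passage to a dual function in \S\ref{S:bilinear} is the device that Manners \cite{Man} calls stashing.

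\subsection{Notation}

Dimensions are over $\FF_2$. We write $(\ ,\ )_v$ for the Hilbert symbol, $\ee(\theta):=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $\ZZ$. After rescaling $\Omega$, we may assume that $|a|,|b|,|c|\leq H$ on $\calF(H)$. We have $|\calF(H)|\asymp H^2$, and \defi{almost all} means all but $o(H^2)$. Set
\[
\ell:=\log\log H,\qquad R:=\exp(\ell^3),\qquad Z:=\exp(\ell^4),\qquad z:=H^{1/\ell^2}.
\]
Implied constants may depend on $k$, on the family, and on the fixed integers $C$ and $m$ introduced later.

\section{Main computation}\label{S:computation}

Fix $k$ and a pair $(a,c)$. Put $\calE:=\calE_k(a,c)$, $\calE':=\calE_{-2k}(c,a)$ and $D:=k^2u'$, so that $\calE$ is the curve $y^2=x((x-k)^2-D)$. Let $\phi\colon\calE\to\calE'$ be the isogeny with kernel $\langle(0,0)\rangle$, and let $\hat\phi$ be its dual.

\subsection{Descent by $2$-isogeny}

See \cite[\S X.4]{Sil} for background. For a place $v$, let $W_v$ be the image of the homomorphism $\calE(\QQ_v)\to\QQ_v^\times/(\QQ_v^\times)^2$ given by $(x,y)\mapsto x$ for $x\neq0$ and by $(0,0)\mapsto u$. Define $W_v'$ in the same way from $\calE'$. By local duality, $W_v$ and $W_v'$ are exact annihilators for the Hilbert symbol.

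Let $V$ and $V'$ be the subgroups of $\QQ^\times/(\QQ^\times)^2$ cut out by the $W_v$ and by the $W_v'$. These are the Selmer groups of $\hat\phi$ and $\phi$, and we represent their elements by squarefree integers when convenient. We have $u\in V$ and $u'\in V'$. A formula of Cassels \cite{Cas65} gives
\begin{equation}\label{E:ratio}
\dim V-\dim V'=\sum_v(\dim W_v-1).
\end{equation}

\begin{lemma}\label{L:local}
Let $p\nmid2k$ be a prime with $p^2\nmid abc$.
\begin{enumerate}
\item If $p\nmid abc$, then $W_p=W_p'$ is the group of unit classes.
\item If $p\mid c$, then $W_p=1$ and $W_p'=\QQ_p^\times/(\QQ_p^\times)^2$.
\item If $p\mid a$, then $W_p=\QQ_p^\times/(\QQ_p^\times)^2$ and $W_p'=1$.
\item If $p\mid b$, then $W_p=\langle u\rangle$ and $W_p'=\langle u'\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the case of good reduction. In cases (ii) and (iv), $\ord_p(D)$ is odd, so the class of an affine point $(x,y)$ is that of the nonzero number $(x-k)^2-D=x^2-2kx+k^2u$.

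Suppose $p\mid c$. If $\ord_p(x-k)\leq0$, this number is a square. Otherwise it has valuation $1$ while $x$ is a unit, which is impossible. So $W_p=1$. Suppose $p\mid b$, so that $\ord_p(u)=-1$. The number is then a square if $\ord_p(x)<0$, and lies in the class of $u$ otherwise. So $W_p=\langle u\rangle$. The rest follows by duality and by exchanging $\calE$ and $\calE'$.
\end{proof}

\subsection{The Cassels--Tate pairing}

There is an exact sequence
\begin{equation}\label{E:exact}
V'\to\Sel_2(\calE/\QQ)\to V
\end{equation}
whose first map kills $u'$. The image of the second map contains $u$. It is the kernel of the Cassels--Tate pairing $\langle\ ,\ \rangle\colon V\times V\to\{\pm1\}$, which is alternating; see \cite{Cas62} and \cite[Theorem~2.1]{Fis}.

We use the Weil pairing definition \cite[\S12.2]{PS}, which takes the following form here. Let $K:=\QQ[X]/(X^2-D)$ and $K_v:=K\otimes\QQ_v$. Then $H^1(\QQ_v,\calE[2])=K_v^\times/(K_v^\times)^2$, with Kummer map $(x,y)\mapsto x-k+\sqrt D$. The maps induced by $\calE[\phi]\to\calE[2]\to\calE'[\hat\phi]$ are the inclusion and the norm.

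A \defi{local point} for $d\in W_v$ is a solution in $\QQ_v$ of
\begin{equation}\label{E:conic}
(x_v-k)^2-D=dy_v^2,\qquad y_v\neq0,
\end{equation}
for which $x_v/d$ is a square or zero. It comes from a point of $\calE(\QQ_v)$ of class $d$, and one exists because such points form a nonempty open set. For $d\in V$, choose a local point at each place. By the Hasse principle, (\ref{E:conic}) also has a rational solution $(x_0,y_0)$. Put $\alpha_v:=x_v-k+\sqrt D$ and $\alpha_0:=x_0-k+\sqrt D$, and choose $\xi_v\in\QQ_v^\times$ with $\alpha_0/\alpha_v\in\xi_v(K_v^\times)^2$. Then
\begin{equation}\label{E:definition}
\langle d,e\rangle=\prod_v(\xi_v,e)_v\qquad(e\in V).
\end{equation}
We will remove the global point from this formula by means of a character that does not depend on the curve.

\begin{lemma}\label{L:lift}
Let $d$ and $e$ be squarefree integers that are independent modulo squares. There is a representation $\rho_{d,e}\colon\Gal_\QQ\to\GL_2(\CC)$ such that:
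\begin{enumerate}
\item its image is a finite $2$-group, and its projectivization cuts out $\QQ(\sqrt d,\sqrt e)$;
\item it is unramified at primes $p\nmid2de$ and tame at odd primes, and the exponent of $2$ in its conductor is absolutely bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
A fixed embedding $\{\pm1\}^2\subseteq\PGL_2(\CC)$ gives the projective representation. By Tate's theorem \cite[\S6]{Ser}, it has a lift on each decomposition group. Moreover, given such lifts, almost all unramified, there is a global lift agreeing with them on the inertia groups. Take unramified lifts at $p\nmid2de$. At $2$ only finitely many projective representations can occur, and we fix a lift of each. The image of the global lift is the product of a $2$-group and a scalar group of odd order. Project to the $2$-group. Tameness at odd primes is then automatic.
\end{proof}

Fix one such $\rho_{d,e}$ for each $(d,e)$. It is scalar on the subgroup fixing $\QQ(\sqrt d,\sqrt e)$ and has trace $0$ elsewhere. Its restriction to $F:=\QQ(\sqrt d)$ is the sum of a character $\psi$ and its Galois conjugate, and their quotient is the character of $F(\sqrt e)/F$. View $\psi$ as an id\`ele class character, with uniformizers corresponding to Frobenius elements. Its component $\psi_v$ on $F_v:=F\otimes\QQ_v$ satisfies
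\begin{equation}\label{E:psi}
\psi_v(w/\bar w)=(\Nm w,e)_v\qquad(w\in F_v^\times).
\end{equation}

\begin{lemma}\label{L:formula}
Let $d,e\in V$ be independent. For any local points for $d$, we have
\[
\langle d,e\rangle=\prod_v\psi_v(\beta_v),\qquad\text{where }\beta_v:=x_v-k+y_v\sqrt d.
\]
\end{lemma}
\begin{proof}
Define $\beta_0\in F$ in the same way from $(x_0,y_0)$. Both $\beta_0$ and $\beta_v$ have norm $D$. We claim that $(\xi_v,e)_v=\psi_v(\beta_0/\beta_v)$ for a suitable $\xi_v$. If $\beta_0=\beta_v$, take $\xi_v=1$. Otherwise $\beta_0-\beta_v$ is invertible, since the two norms agree. Hence
\[
B:=(x_0-k)(x_v-k)-dy_0y_v-D=-\tfrac12\Nm(\beta_0-\beta_v)
\]
is nonzero. The element $\gamma:=\alpha_0\bar\alpha_v$ has norm $(dy_0y_v)^2$ and trace $2B+2dy_0y_v$, so $(\gamma-dy_0y_v)^2=2B\gamma$. As $\alpha_0/\alpha_v=\gamma/(dy_v^2)$, we may take $\xi_v=2dB$.

The element $w:=\sqrt d\,(1-\beta_0/\beta_v)$ satisfies $w/\bar w=\beta_0/\beta_v$ and $\Nm w=2dB/D$. We have $(D,e)_v=1$ because $D\in W_v'$. The claim now follows from (\ref{E:psi}). The lemma follows from (\ref{E:definition}), since $\prod_v\psi_v(\beta_0)=1$ and $\langle d,e\rangle=\pm1$.
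\end{proof}

\subsection{Varying the curve}

For a family with modulus $M$, let $S$ be the set of primes dividing $M$. We call the family \defi{normalized} if the following hold.
\begin{enumerate}
\item[(a)] We have $24k\mid M$, and $\Omega=I\times J$ is a compact rectangle on which $abc\neq0$.
\item[(b)] For $p\in S$, the valuations of $a$, $b$ and $c$ at $p$ are constant on the family.
\item[(c)] For $v\in S\cup\{\infty\}$, the group $W_v$ is constant on the family. For all independent $d,e$ with $d\in W_v$, local points can be chosen so that $\psi_v(\beta_v)$ is constant too.
\end{enumerate}

\begin{lemma}\label{L:cover}
Let $\calF$ be a family and let $w$ be sufficiently large. There are finitely many normalized families $\calF_i$ with $S=\{p\leq w\}$ such that, for large $H$, the $\calF_i(H)$ are disjoint subsets of $\calF(H)$ covering all but a proportion $1/w$ of it.
\end{lemma}
\begin{proof}
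The groups $W_v$, $W_v'$ and the local points make sense for any $u\in\QQ_v-\{0,1\}$. A local point at $u_0$ deforms, with the same $x_v$, to all nearby $u$. So neither $W_v$ nor $W_v'$ shrinks near $u_0$, and by duality both are locally constant. There are finitely many algebras $F_v$. By Lemma~\ref{L:lift}(ii), on each of them all our characters $\psi_v$ are trivial on a common neighborhood of $1$. Thus (c) holds on a neighborhood of $u_0$. Now delete small neighborhoods of the lines $abc=0$ from $\Omega$ and from $\ZZ_p^2$ for $p\leq w$, and fill almost all of what remains with small rectangles and residue classes.
\end{proof}

In a normalized family, we write $b_S$ and $c_S$ for the constant $S$-parts of $b$ and $c$, including their signs. A pair is \defi{admissible} if $p^2\nmid abc$ for all $p\notin S$. By (\ref{E:ratio}) and Lemma~\ref{L:local}, there is a constant $\kappa$ such that every admissible pair satisfies
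\begin{equation}\label{E:kappa}
\dim V-\dim V'=\omega(a)-\omega(c)+\kappa.
\end{equation}

\begin{prop}\label{P:variation}
Fix a normalized family, nonzero integers $A$ and $b$, and independent squarefree integers $d,e$ dividing $MAb$. There are a complex number $\epsilon$ with $|\epsilon|=1$ and a Dirichlet character $\chi$ modulo $b$ such that
\[
\langle d,e\rangle=\epsilon\prod_{q\mid c,\ q\notin S}\chi(q)\cdot\tfrac12\tr\rho_{d,e}(\Frob_q)
\]
for all admissible pairs in the family with $a+c=b$, $A\mid a$ and $d,e\in V$.
\end{prop}
\begin{proof}
We compute the factors in Lemma~\ref{L:formula}. Those at $S\cup\{\infty\}$ are constant, so take $p\notin S$. Recall that $\psi_p$ is tame.

First suppose that $d$ is a square in $\QQ_p$. Write $\psi_p=(\psi',\psi'')$ on $F_p^\times=\QQ_p^\times\times\QQ_p^\times$. Take $x_p$ to be a square of large absolute value. For one sign of $y_p$, we have $\beta_p=(\beta,D/\beta)$ with $\beta\in2(\QQ_p^\times)^2$. By (\ref{E:psi}),
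\[
\psi_p(\beta_p)=(2,e)_p\,\psi''(k^2c/b).
\]
This equals $1$ if $p\nmid Abc$. It is constant if $p\mid A$, since then $c\equiv b\pmod p$. If $p\mid b$, it is a constant times a character of $c$ modulo $p$. If $p\mid c$, then $d$ and $e$ are necessarily squares in $\QQ_p$ by Lemma~\ref{L:local}, and the factor is $\psi''(p)=\frac12\tr\rho_{d,e}(\Frob_p)$.

Now suppose that $F_p$ is a field and $p\nmid b$. Then $\beta_p$ is a unit, since its norm is. If $p\nmid A$, then $\psi_p$ is unramified and the factor is $1$. If $p\mid A$, it is enough to make the residue of $\beta_p$ constant. When $p\mid d$, we have $x_p\in p\ZZ_p$ and the residue is $-k$. When $p\nmid d$, fix $x_p\in\ZZ$ such that $x_p/d$ and $x_p-2k$ are nonzero squares modulo $p$. This is possible because $dX^2-2k=Y^2$ has $p+1>4$ solutions modulo $p$, of which at most four have $XY=0$. Equation (\ref{E:conic}) then reduces to $dy_p^2\equiv x_p(x_p-2k)$, so we can fix $y_p$ modulo $p$ as well.

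Finally suppose that $F_p$ is a field and $p\mid b$. By Lemma~\ref{L:local}, $d/u$ is a square in $\QQ_p$. Taking $x_p=0$ gives the factor $\psi_p(k\sqrt u-k)=\psi_p(k\sqrt u)$. Lemma~\ref{L:formula} holds for either square root, so $\psi_p(-1)=1$. Hence $\psi_p=\chi_p^2$ on $\ZZ_p^\times$ for some character $\chi_p$ modulo $p$. For two pairs as in the statement, we have $u_1/u_2=\lambda^2$ with $\lambda\in\ZZ_p^\times$, and $\lambda^2\equiv c_1/c_2\pmod p$. The ratio of their factors is $\psi_p(\lambda)=\chi_p(c_1/c_2)$. So this factor is again a constant times a character of $c$ modulo $p$.

Multiplying the factors and using that $c_S$ is constant proves the proposition.
\end{proof}

\section{Typical specializations}\label{S:typical}

\begin{lemma}\label{L:anatomy}
There is an absolute constant $\sigma>0.364$ such that, in every family, the pairs in $\calS$ with $\omega(a)-\omega(c)$ of a given parity have density $\sigma/4$. Moreover, almost all pairs have the following properties.
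\begin{enumerate}
\item We have $\omega(abc)\leq4\ell$ and $|\omega(a)-\omega(c)|\geq\ell^{2/5}$, and at most $\ell^{1/3}$ primes $p>z$ divide $abc$.
\item Some prime factor of $c$ lies in $[\exp(\sqrt{\log H}),z]$, and no two prime factors of $c$ satisfy $q<q'<(1+1/\log H)q$.
\item If the pair is in $\calS$, then $|c|$ is a product of two integers exceeding $z^3|a|/P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n$ be uniformly distributed on the integers of a fixed residue class in $HI$, where $I$ is a fixed compact interval not containing $0$. Let $p_1\geq p_2\geq\cdots$ be its prime factors. We claim that
\[
(\log p_i/\log|n|)_i,\qquad(\omega(n)-\ell)/\sqrt\ell,\qquad\omega(n)\bmod2
\]
converge jointly to independent variables that are Poisson--Dirichlet, Gaussian and uniform. For the last two together, this is the Selberg--Delange estimate for the mean of $\zeta^{\omega(n)}$ with $|\zeta|=1$, cf.~\cite[II.5--6]{Ten}.

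To include the first, fix $\varepsilon>0$. By M\"obius inversion, a bounded function of the set of primes $p>H^\varepsilon$ dividing $n$ equals $\sum_{f\mid n}\gamma(f)$, where $\gamma\ll_\varepsilon1$ is supported on squarefree products of such primes. The sum of $1/f$ over these $f\leq H$ is $O_\varepsilon(1)$, and those with $f>H^{1-\eta}$ contribute $O_\varepsilon(\eta)+o(1)$. For each other $f$, the quotient $n/f$ runs over a progression of length $\gg H^\eta$, where the Selberg--Delange estimate applies. Also $\omega(n)=\omega(f)+\omega(n/f)$ outside a set of $o(H)$ integers $n$, and $\omega(f)\leq1/\varepsilon$. Letting $\eta\to0$ and then $\varepsilon\to0$ proves the independence. It also shows that the first limit does not depend on the interval or the class, so that it is given by Billingsley's theorem \cite{Bil}.

Up to an arbitrarily small proportion, a family is a finite union of products of two such progressions; the pairs with a common prime factor above $w$ number $O(H^2/w)$. So in any family, the data attached to $a$ and $c$ converge to two independent copies of this limit.

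Let $(\beta_i)$ and $(\beta_i')$ be independent Poisson--Dirichlet sequences, and let $\mu$ be the supremum of the subsums of $(\beta_i')$ that are at most $1/2$. It is a continuous function of the sequence, being the supremum of $\min(x,1-x)$ over all subsums $x$. The second condition defining $\calS$ becomes $1-\beta_1<\mu$. Let $\sigma$ be its probability. Equality has probability $0$, since $\beta_1$ has no atoms. This gives the density $\sigma/4$, part (iii), and the lower bound for $|\omega(a)-\omega(c)|$.

On $[1/2,1]$ the variable $\beta_1$ has density $1/x$, so $\sigma$ is the mean of $-\log(1-\mu)$. If $\beta_1'>1/2$, then $\mu=1-\beta_1'$. Otherwise some partial sum lies in $[1/3,2/3]$, and so $\mu\geq1/3$. Therefore
\[
\sigma\geq\int_{1/2}^1\frac{-\log x}{x}\,dx+(1-\log2)\log\tfrac32=0.3646\ldots.
\]

The rest of (i) follows from the Hardy--Ramanujan theorem and from $\sum_{z<p\leq H}1/p\ll\log\ell$. By the sieve, the first condition in (ii) fails for a proportion $O(\sqrt{\log H}/\log z)$ of pairs. The second fails for a proportion $O(\sum1/(qq'))=O(\ell/\log H)$.
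\end{proof}

Fix an integer $C\geq2$. Consider the nontrivial irreducible Artin representations of $\Gal_\QQ$ that have nilpotent image and degree at most $C$. We call one of them \defi{relevant} to a pair if its conductor divides $(abcr)^C$ for some positive integer $r\leq R^2$. Sums of Frobenius traces below omit the ramified primes.

\begin{lemma}\label{L:primes}
Almost all pairs have the following properties.
\begin{enumerate}
\item Each relevant quadratic character $\chi$ satisfies $\sum_{p\leq x}\chi(p)/p\leq5\log\ell$ for all $x\leq H$.
\item Each relevant $\rho$ of degree at least $2$ satisfies $|\sum_{q\leq x}\tr\rho(\Frob_q)|\leq QZ^{-1/2}$ whenever $x\leq Q$ and $\exp(\sqrt{\log H})\leq Q\leq H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Irreducible Artin representations with nilpotent image are cuspidal automorphic \cite[Chapter~3, \S7]{AC}. We use the following consequence of \cite[Theorem~1.1]{HT} and of the polynomial bound for the number of cuspidal representations recalled there. For fixed $n$ and $\delta>0$, the cuspidal $L$-functions of $\GL_n/\QQ$ with analytic conductor at most $X$ have altogether $\ll X^{O_n(\delta)}$ zeros with real part at least $1-\delta$ and imaginary part in $[-X,X]$.

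Call one of our representations \defi{exceptional} if its conductor $\mathfrak f$ exceeds $Z$ and its $L$-function has a zero with real part at least $1-\delta$ and imaginary part in $[-Z,Z]$. Fix $\delta\leq1/2$ so small that $O(X^{1/(8C)})$ exceptional representations have conductor at most $X$.

For given $\mathfrak f$ and $r$, the condition $\mathfrak f\mid(abcr)^C$ forces $abc$ to be divisible by a specific integer $n\geq\mathfrak f^{1/C}/R^2$. One of $a,b,c$ is then divisible by a divisor of $n$ that is at least $n^{1/3}$, and this happens for $O(H^2n^{-1/4})$ pairs. Summing over $r$ and over dyadic ranges of $\mathfrak f$, we find that $O(H^2R^3Z^{-1/(8C)})=o(H^2)$ pairs have an exceptional relevant representation. Discard them.

Let $\rho$ be relevant, so $\log\mathfrak f\ll\log H$. If $\mathfrak f>Z$, the explicit formula \cite[Chapter~5]{IK}, truncated at height $\min(x,Z)$, gives
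\begin{equation}\label{E:explicit}
\sum_{q\leq x}\tr\rho(\Frob_q)\log q\ll x(x^{-\delta}+Z^{-1})(\log H)^3\qquad(2\leq x\leq H).
\end{equation}
Both parts follow by partial summation. In (i) we bound the primes up to $(\log H)^{5/\delta}$ trivially, and in (ii) those up to $\sqrt Q$.

Now let $\mathfrak f\leq Z$. Part (i) holds because, for $x\geq2$,
\[
\sum_{p\leq x}\chi(p)/p=\log L(1+1/\log x,\chi)+O(1)\leq\log\log Z+O(1).
\]
For (ii), $\rho$ is induced from a nontrivial Hecke character $\Psi$ of a field of degree at most $C$. The classical zero-free region \cite[Theorem~5.35]{IK} excludes zeros up to height $Z$ with real part above $1-c_0/\log Z$, where $c_0=c_0(C)>0$, apart from one possible real zero when $\Psi$ is quadratic.

We exclude that zero as in \cite{Sta}. If $\Psi$ is quadratic, then $\rho$ cuts out a nilpotent extension of bounded degree and of discriminant $Z^{O(1)}$. Its zeta function is $\zeta(s)L(s,\rho)^2$ times an entire function, and has at most a simple zero in such a region. So there is no real zero once $c_0$ is small enough. Thus (\ref{E:explicit}) holds with $c_0/\ell^4$ in place of $\delta$, which suffices for (ii).
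\end{proof}

We can now show that the smaller Selmer group is as small as possible.

\begin{lemma}\label{L:small}
In a normalized family, almost all admissible pairs with $\omega(a)>\omega(c)$ have $V'=\langle u'\rangle$ and $\dim V'=1$.
\end{lemma}
\begin{proof}
We need only consider pairs satisfying Lemma~\ref{L:anatomy}(i),(ii) and Lemma~\ref{L:primes}(i). For these, $u'$ is not a square. Suppose there is an $e\in V'-\langle u'\rangle$. By Lemma~\ref{L:local}, we can write
\[
e=e_0b_1c_1,\qquad b=b_Sb_1b_2,\qquad c=c_Sc_1c_2,
\]
with $e_0\mid M$ and $b_i,c_i>0$. Replacing $e$ by $eu'$ if necessary, we have $b_1c_1\leq b_2c_2$, and hence $\min(b_1,c_1)\leq H^{1/2}$. Let $\chi$ be the character of $\QQ(\sqrt e)$; it is relevant. The local conditions give $\chi(p)=1$ for $p\mid ab_2$ with $p\notin S$, and $\legendre{e_0b_Sc_Sb_2c_2}{p}=1$ for $p\mid b_1$.

Let $\calP$ be the set of primes $p\leq z$ outside $S$. Give the tuple $(e_0,b_1,b_2,c_1,c_2)$ the weight $2^{-\omega(b_1c_1)}\prod_{p\in\calP}h_p$, where
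\[
h_p:=\begin{cases}
1+\chi(p)&\text{if }p\mid a,\\
(1+\chi(p))/2&\text{if }p\mid b_2,\\
1+\legendre{e_0b_Sc_Sb_2c_2}{p}&\text{if }p\mid b_1,\\
1/2&\text{if }p\mid c_2,\\
1&\text{otherwise.}
\end{cases}
\]
Each tuple that arises has weight at least $2^{\omega(a)-\omega(c)-O(\ell^{1/3})}\geq2^{\ell^{2/5}/2}$. So it suffices to show that these tuples have total weight at most $H^2\ell^{O(1)}$.

First consider those with $c_1\leq H^{1/2}$. Fix everything except $c_2$. For $p\in\calP$ with $p\nmid bc_1$, the function $h_p$ of $c_2\bmod p$ equals $1$ outside two special classes, namely $p\mid c_2$ and $p\mid a$. Its mean is $1+(\chi(p)-\frac12)/p$. For $p\mid b_1$ its mean is $1$, and for $p\mid b_2c_1$ it is constant.

Sort the $c_2$ by their residues modulo the primes of $\calP$ dividing $b_1$, and by the list of all special classes that contain them. This fixes $c_2$ modulo an integer $f\leq z^{4\ell}=H^{o(1)}$, and excludes two classes modulo each remaining $p\in\calP$ with $p\nmid bc_1$. By the upper bound sieve, each type contains $\ll\frac{H}{c_1f}\prod(1-2/p)$ integers, the product being over these remaining primes. Summing over the types produces the product of the means. Hence
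\[
\sum_{c_2}\prod_{p\in\calP,\,p\nmid b_2}h_p\ll\frac H{c_1}\prod_{p\in\calP,\,p\nmid bc_1}\Big(1+\frac{\chi(p)-\frac12}{p}\Big)\ll\frac{H\ell^{O(1)}}{c_1\sqrt{\log H}}.
\]

Any multiplicative function $0\leq g\leq1$ satisfies $\sum_{n\leq x}g(n)\ll\frac{x}{\log2x}\exp(\sum_{p\leq x}g(p)/p)$, cf.~\cite[III.3]{Ten}. With Lemma~\ref{L:primes}(i), this gives
\[
\sum_{b_2\leq H/b_1}\ \prod_{p\in\calP,\,p\mid b_2}\frac{1+\chi(p)}2\ll\frac{H\ell^{O(1)}}{b_1\sqrt{\log(2H/b_1)}}.
\]
It also gives $\sum_{n\leq x}2^{-\omega(n)}\ll x/\sqrt{\log2x}$, whence
\[
\sum_{c_1\leq H}\frac{2^{-\omega(c_1)}}{c_1\sqrt{\log H}}\ll1\qquad\text{and}\qquad\sum_{b_1\leq H}\frac{2^{-\omega(b_1)}}{b_1\sqrt{\log(2H/b_1)}}\ll1.
\]
These estimates prove the required bound.

For the tuples with $b_1\leq H^{1/2}$, sum first over $b_2$. The mean of $h_p$ for $p\nmid b_1c$ is now $1+(\frac32\chi(p)-\frac12)/p$, which gives the bound $H\ell^{O(1)}/(b_1\sqrt{\log H})$. The sum over $c_2$ contributes $H\ell^{O(1)}/(c_1\sqrt{\log(2H/c_1)})$, and we conclude as before.
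\end{proof}

\section{A bilinear estimate}\label{S:bilinear}

In this section $R\geq2$ is a free parameter and implied constants are absolute. A complex-valued function is \defi{$1$-bounded} if its absolute value is at most $1$. For $f\colon\ZZ\to\CC$ of finite support, put $\hat f(\theta):=\sum_nf(n)\ee(n\theta)$.

\begin{prop}\label{P:bilinear}
Let $A$ be a positive integer, let $Q\geq2$ and $X,Y\geq AR^3$, and set $U:=QXY$ and $N:=U/A$. For each integer $b$ coprime to $A$ with $|b|\leq U$, let $\lambda_b$, $\alpha_b$ and $\beta_b$ be $1$-bounded functions. Assume they are supported on the primes in $(R,Q]$, the integers in $[1,X]$ and the integers in $[1,Y]$, respectively. Suppose that
\begin{equation}\label{E:hypothesis}
\Big|\sum_{q\leq x}\lambda_b(q)\chi(q)\Big|\leq QR^{-5}
\end{equation}
for all $b$, all $x$, all positive integers $r\leq R$ and all characters $\chi$ modulo $(Ar)^2$. Then every $1$-bounded $g\colon\ZZ\to\CC$ satisfies
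\[
\sum_b\Big|\sum_{qxy\equiv b\ (A)}\lambda_b(q)\alpha_b(x)\beta_b(y)\,g\Big(\frac{b-qxy}{A}\Big)\Big|\ll UNR^{-1/48}\log U.
\]
\end{prop}

The coefficients may depend on $b$ in any way, but $g$ may not. We will use two standard bounds of Vinogradov, cf.~\cite[Chapter~13]{IK}. If $|\theta-j/r|\leq r^{-2}$ with $\gcd(j,r)=1$, and $K,K'\geq1$, then
\begin{align}
\sum_{|h|\leq K}\min(K',\|h\theta\|^{-1})&\ll KK'\Delta,\label{E:V1}\\
\sum_{0\leq h\leq K}\ \sum_{0\leq h'\leq K'}\alpha(h)\beta(h')\ee(\theta hh')&\ll KK'\Delta^{1/2},\label{E:V2}
\end{align}
where $\alpha,\beta$ are $1$-bounded and $\Delta:=(\frac1K+\frac1{K'}+\frac1r+\frac r{KK'})\log2r$. We first treat the case where $g$ is an additive character.

\begin{lemma}\label{L:additive}
In the setting of Proposition~\ref{P:bilinear}, for every $b$ and every real $\theta$ we have
\[
\sum_{qxy\equiv b\ (A)}\lambda_b(q)\alpha_b(x)\beta_b(y)\ee(\theta qxy)\ll NR^{-1/2}(\log U)^2.
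\]
\end{lemma}
\begin{proof}
Choose a reduced fraction $j/r$ with $r\leq U/(A^2R)$ and $|A^2\theta-j/r|\leq A^2R/(rU)$.

Suppose $r>R$. Treat $qx$ as one variable; its coefficient is $O(\log U)$. Fix the residues of $qx$ and $y$ modulo $A$, which can be done in at most $A$ ways. The resulting sum has the form (\ref{E:V2}), with frequency $A^2\theta$ and lengths $QX/A$ and $Y/A$. It is $O(UA^{-2}R^{-1/2}(\log U)^2)$, as required.

Suppose $r\leq R$. Then $\theta=j/(A^2r)+\vartheta$ with $|\vartheta|\leq R/U$. Cut each of $(0,X]$ and $(0,Y]$ into $\lceil R^2\rceil$ equal intervals. On a product of two intervals with corner $(x_0,y_0)$, replace $\ee(\vartheta qxy)$ by $\ee(\vartheta qx_0y_0)$. The whole sum has $O(N)$ terms, so the total error is $O(N/R)$.

Write $r=r_1r_2$, where $r_2$ is the largest divisor of $r$ coprime to $A$, and put $A_1:=Ar_1$. Fix the classes of $q$, $x$ and $y$ modulo $r_2$ and the class of $qxy$ modulo $A_1$. There are at most $R^3$ choices. We have $j/(A^2r)=j_1/A_1^2+j_2/r_2$ for some integers $j_1,j_2$. For any integer $n$, the map $w\mapsto\ee(j_1n(w-1)/A_1^2)$ is a character of the subgroup $w\equiv1\pmod{A_1}$ of $(\ZZ/A_1^2\ZZ)^\times$, and it extends to the whole group. So on our classes, $\ee(jqxy/(A^2r))$ is a constant times a character of $qxy$ modulo $A_1^2$.

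Detect the classes of $q$ modulo $r_2$ and of $qxy$ modulo $A_1$ with characters. By (\ref{E:hypothesis}) and partial summation, every resulting sum over $q$ is $O(QR^{-4})$. So each piece is
\[
\ll\frac{QR^{-4}}{\varphi(A_1)}\sum_{\chi\bmod A_1}\Big|\sum_x\alpha'(x)\chi(x)\Big|\,\Big|\sum_y\beta'(y)\chi(y)\Big|\ll QR^{-4}\cdot\frac{XY}{R^4A_1}.
\]
Here $\alpha'$ and $\beta'$ are $1$-bounded functions on intervals of lengths $\asymp X/R^2\geq A_1$ and $\asymp Y/R^2\geq A_1$, and we have used Cauchy--Schwarz and orthogonality. The $O(R^7)$ pieces contribute $O(N/R)$.
\end{proof}

Next we treat functions with small Fourier transform.

\begin{lemma}\label{L:uniform}
Let $R_0\geq1$ and $X,Y\geq\max(2,AR_0^3)$, and set $U:=XY$ and $N:=U/A$. Let $f$ be $1$-bounded and supported in $[-2N,2N]$, with $|\hat f|\leq\eta N$. For arbitrary $1$-bounded $\alpha_b$ on $[1,X]$ and $\beta_b$ on $[1,Y]$, we have
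\[
\sum_{\substack{|b|\leq U\\ \gcd(b,A)=1}}\Big|\sum_{xy\equiv b\ (A)}\alpha_b(x)\beta_b(y)f\Big(\frac{b-xy}A\Big)\Big|\ll UN(R_0^{-1}+R_0^2\eta)^{1/4}(\log U)^{1/2}.
\]
\end{lemma}
\begin{proof}
Split the inner sums according to the classes of $x$ and $y$ modulo $A$. This gives $O(UA)$ sums in all. By two applications of Cauchy--Schwarz, the fourth power of the absolute value of each is
\[
\ll\frac{U^2}{A^4}\sum_{x,x'}\Big|\sum_yf\Big(\frac{b-xy}A\Big)\bar f\Big(\frac{b-x'y}A\Big)\Big|^2,
\]
where $x,x',y$ run over their ranges and classes. Let $\Box$ be the sum of these double sums over all $b\in\ZZ$ and all classes with $xy\equiv b\pmod A$. By H\"older's inequality, the fourth power of the quantity to be estimated is $O(U^4N\,\Box)$. So we must show that
\begin{equation}\label{E:box}
\Box\ll N^3(R_0^{-1}+R_0^2\eta)(\log U)^2.
\end{equation}

Expand the square, using a second variable $y'$. Substitute $y'=y+Ah$, $x'=x+Ah'$ and $b=An+xy$. With $G_j(n):=f(n)\bar f(n-j)$, we get
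\[
\Box=\sum_{h,x,h'}\ \sum_y\sum_nG_{hx}(n)\,\overline{G_{hx'}(n-h'y)},
\]
where $y$ runs over an interval depending on $h$. Parseval's identity and the inequality $2|\hat G_{hx}\hat G_{hx'}|\leq|\hat G_{hx}|^2+|\hat G_{hx'}|^2$ give $\Box\ll\int_0^1\Gamma(\theta)\Phi(\theta)\,d\theta$, where
\[
\Gamma(\theta):=\sum_{|h|\leq Y/A}\ \sum_{1\leq x\leq X}|\hat G_{hx}(\theta)|^2,\qquad\Phi(\theta):=\sum_{|h'|\leq X/A}\min(Y,\|h'\theta\|^{-1}).
\]
Clearly $\int_0^1\Gamma\ll N^2$ and $\Phi\ll N$. Parseval's identity also gives
\[
\sum_j|\hat G_j(\theta)|^2=\int_0^1|\hat f(\theta+\xi)|^2|\hat f(\xi)|^2\,d\xi\ll\eta^2N^3,
\]
and hence $\sum_j|\hat G_j(\theta)|^4\ll\eta^2N^5$. A nonzero $j$ has at most $\tau(|j|)$ representations as $hx$, where $\tau$ is the divisor function, and $\sum_{j\leq N}\tau(j)^2\ll N(\log U)^3$. Separating $h=0$ and applying Cauchy--Schwarz, we obtain
\[
\Gamma(\theta)\ll XN^2+\eta N^3(\log U)^2\ll N^3(R_0^{-3}+\eta)(\log U)^2.
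\]

For each $\theta$, choose a reduced fraction $j/r$ with $r\leq N/R_0$ and $|\theta-j/r|\leq R_0/(rN)$. If $r>R_0$, then $\Phi(\theta)\ll NR_0^{-1}\log U$ by (\ref{E:V1}). These $\theta$ contribute $O(N^3R_0^{-1}\log U)$ to the integral. The other $\theta$ lie in a set of measure $O(R_0^2/N)$ and contribute $O(R_0^2\sup\Gamma)$. This proves (\ref{E:box}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bilinear}]
Denote the left side by $\Lambda(g)$. Choose $\zeta_b$ with $|\zeta_b|=1$ so as to remove the absolute values. Then $\Lambda(g)=\sum_ng(n)\calD(n)$, where
\[
\calD(n):=\sum_{\substack{b,q,x,y\\ b-qxy=An}}\zeta_b\lambda_b(q)\alpha_b(x)\beta_b(y).
\]
The function $f:=\overline{\calD}/U$ is $1$-bounded and supported in $[-2N,2N]$. Applying Lemma~\ref{L:additive} to each $b$ gives $\hat f\ll NR^{-1/2}(\log U)^2$. Now apply Lemma~\ref{L:uniform} to $f$ with $R_0=R^{1/6}$, treating $qx$ as one variable with coefficient $O(\log U)$. This gives
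\[
U^{-1}\sum_n|\calD(n)|^2=\sum_nf(n)\calD(n)\leq\Lambda(f)\ll UNR^{-1/24}(\log U)^2.
\]
The proposition follows, since $\Lambda(g)^2\ll N\sum_n|\calD(n)|^2$.
\end{proof}

\section{Proof of Theorem~\ref{T:distribution}}

The density of $\calS$ is given by Lemma~\ref{L:anatomy}. Fix a normalized family with $S=\{p\leq w\}$ and $w$ large. Negating all pairs if necessary, we may assume $c>0$. The inadmissible pairs have upper density $O(1/w)$, with an absolute constant. By Lemma~\ref{L:cover}, it suffices to prove the limit formula for this family up to an error $O(1/w)$, again with an absolute constant.

Lemma~\ref{L:primes} holds for every fixed $C$, so it still holds when $C$ tends to infinity slowly enough with $H$. Call an admissible pair in $\calS$ \defi{typical} if it satisfies the conclusions of Lemmas~\ref{L:anatomy}, \ref{L:primes} (for this $C$) and \ref{L:small}, and if $c$ has distance at least $H/\sqrt{\log H}$ from the endpoints of $HJ$. Almost all admissible pairs in $\calS$ are typical.

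\subsection{Cells}

Consider the admissible pairs in $\calF(H)$ for which $|a|=AP$ with $P$ a prime exceeding $\max(A,M)$. These include the typical pairs, by Lemma~\ref{L:anatomy}(iii). Write $c=c_Sq_1\cdots q_\nu$ with primes $q_1<\cdots<q_\nu$. Partition $[1,\infty)$ into half-open intervals whose endpoints are the powers of $1+1/\log H$. Two such pairs lie in the same \defi{cell} if they have the same $A$, $b$ and $\nu$, and if for each $i$ they agree in
\begin{itemize}
\item the interval containing $q_i$,
\item the class of $q_i$ modulo $M$,
\item the symbols $\legendre{q_i}{p}$ for all $p\mid Ab$ with $p\notin S$.
\end{itemize}
Let $\calQ_i$ be the set of primes satisfying the conditions on $q_i$. It consists of the primes of an interval that lie in a coset of a subgroup of $(\ZZ/MAb\ZZ)^\times$.

A cell is \defi{good} if it contains a typical pair. For given $A$ and $b$ there are at most $\exp(O(\ell^2))$ good cells, since $\nu$ and $\omega(Ab)$ are at most $4\ell$. All pairs in a good cell lie in $\calS$.

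Let $g_A$ be the indicator function of the integers $n$ for which $An\in HI$ and $|n|$ is a prime exceeding $\max(A,M)$. It does not depend on $b$. In a good cell the $\calQ_i$ are disjoint, and every product $c_Sq_1\cdots q_\nu$ with $q_i\in\calQ_i$ lies in $HJ$. So the cell consists exactly of the pairs $(b-c,c)$ with
\begin{equation}\label{E:cell}
c=c_Sq_1\cdots q_\nu,\qquad q_i\in\calQ_i,\qquad c\equiv b\pmod A,\qquad g_A\big((b-c)/A\big)=1.
\end{equation}

Let $V_0\subseteq V$ be the subgroup of classes with even valuation at $P$. Since $\ord_P(u)=1$, we have $V=\langle u\rangle\oplus V_0$.

\begin{lemma}\label{L:cell}
The subgroup $V_0\subseteq\QQ^\times/(\QQ^\times)^2$ is constant on a good cell, and has dimension $\omega(a)-\omega(c)+\kappa$. Each pair in the cell has $\dim\Sel_2(\calE/\QQ)=1+s(a,c)$, where $s(a,c)$ is the dimension of the kernel of the pairing restricted to $V_0$.
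\end{lemma}
\begin{proof}
By Lemma~\ref{L:local}, $V_0$ consists of the squarefree $d\mid MAb$ that lie in $W_v$ for $v\in S\cup\{\infty\}$ and for $v\mid b$, and that are squares modulo every $q_i$. For $p\mid b$ outside $S$, the group $W_p=\langle-c/b\rangle$ is determined by $\legendre cp$, and so by the cell. The symbols $\legendre d{q_i}$ are determined by the cell through quadratic reciprocity. Thus $V_0$ is constant.

By (\ref{E:kappa}), $\dim V'$ is constant as well. It equals $1$ because the cell contains a typical pair, and this gives $\dim V_0$. As $u'$ is not a square, $V'=\langle u'\rangle$ throughout the cell. By (\ref{E:exact}), $\Sel_2(\calE/\QQ)$ is isomorphic to the kernel of the pairing on $V$. This kernel contains $u$, which proves the last statement.
\end{proof}

\subsection{Equidistribution of the pairing}

For a pair in a good cell, the pairing defines a character $B_{a,c}\colon\bigwedge^2V_0\to\{\pm1\}$. Fix $m\geq1$. Let $\Sigma(A,b)$ be the largest value of
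\[
\Big|\sum_{(a,c)\in\text{cell}}B_{a,c}(\Theta)\Big|
\]
over the good cells with the given $A$ and $b$, and over the nonzero $\Theta\in\bigwedge^2V_0$ that are sums of $m$ elements $d\wedge e$. Put $\Sigma(A,b)=0$ if there is no such cell.

\begin{lemma}\label{L:cancellation}
We have $\sum_{A,b}\Sigma(A,b)\ll H^2R^{-1/48}(\log H)^5$.
\end{lemma}
\begin{proof}
For each $(A,b)$, choose a cell and a $\Theta$ attaining the maximum. A shortest expression $\Theta=\sum_{i=1}^jd_i\wedge e_i$ has $1\leq j\leq m$, and its $2j$ entries are independent. Put $\rho:=\bigotimes_i\rho_{d_i,e_i}$. Its character has absolute value $2^j$ on a subgroup of index $4^j$ and vanishes elsewhere. So $\rho$ is irreducible of degree $2^j\geq2$. By Proposition~\ref{P:variation}, on the cell we have
\[
B_{a,c}(\Theta)=\epsilon\prod_{i=1}^\nu\lambda(q_i),\qquad\lambda(q):=2^{-j}\chi(q)\tr\rho(\Frob_q),
\]
for a constant $\epsilon$ with $|\epsilon|=1$ and a character $\chi$ modulo $b$.

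Take a typical pair in the cell. By Lemma~\ref{L:anatomy}(ii),(iii), its $c$ factors as $qxy$, where $q=q_{i_0}$ lies in $[\exp(\sqrt{\log H}),z]$ and $x,y\geq Az\geq AR^3$. Here $x$ is $c_S$ times a product of some of the other $q_i$, and $y$ is the product of the rest. Use the same partition of the indices for all the products in (\ref{E:cell}). Choose powers of two $Q$, $X$ and $Y$ that bound the three factors and exceed them by at most a constant factor, with $H\leq QXY\ll H$.

The sum over the cell is now, up to $\epsilon$, the inner sum of Proposition~\ref{P:bilinear} with $g=g_A$, where $\lambda_b$ is the restriction of $\lambda$ to $\calQ_{i_0}$. We check (\ref{E:hypothesis}). The indicator function of the coset defining $\calQ_{i_0}$ is an average of characters modulo $MAb$ with coefficients of absolute value $1$. So, up to an error $O(\log H)$, we need only bound sums over an interval of the Frobenius traces of $\rho\otimes\chi'$, where $\chi'$ has modulus $MA^2br^2$ and $r\leq R$. This representation is irreducible and has nilpotent image. By Lemma~\ref{L:lift}, its conductor divides a power of $MAbr$ whose exponent depends only on $m$. It is therefore relevant to the typical pair when $H$ is large. Lemma~\ref{L:primes}(ii) gives the bound $O(QZ^{-1/2}+\log H)$, which is less than $QR^{-5}$.

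For fixed $A$, sort the $b$ according to the $O((\log H)^3)$ possible triples $(Q,X,Y)$. Proposition~\ref{P:bilinear} gives $\sum_b\Sigma(A,b)\ll H^2A^{-1}R^{-1/48}(\log H)^4$. Now sum over $A\leq H$.
\end{proof}

\subsection{Moments}

Let $p_n(s)$ be the probability that a uniformly random alternating form on $\FF_2^n$ has a kernel of dimension $s$. It vanishes unless $s\leq n$ and $s\equiv n\pmod2$. In that case, choosing the kernel and then a nondegenerate form on the quotient gives
\[
p_n(s)=2^{-s(s-1)/2}\prod_{i=1}^s\frac{1-2^{-(n-s+i)}}{1-2^{-i}}\prod_{i=1}^{(n-s)/2}(1-2^{1-2i}).
\]
Thus $p_n(s)\leq4\cdot2^{-s(s-1)/2}$, and $p_n(s)\to2\pi_s$ as $n\to\infty$ with $n\equiv s\pmod2$.

In a good cell with $\dim V_0=n$, we have
\[
2^{m\,s(a,c)}=2^{-mn}\sum_{d_1,e_1,\ldots,d_m,e_m\in V_0}B_{a,c}\Big(\sum_id_i\wedge e_i\Big).
\]
The terms with $\sum_id_i\wedge e_i=0$ contribute $\sum_sp_n(s)2^{ms}$, as one sees by averaging the same identity over all alternating forms. Since $n\ll\ell$, the other terms, summed over all pairs in good cells, contribute at most
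\[
\exp(O(\ell^2))\sum_{A,b}\Sigma(A,b)=o(H^2)
\]
by Lemma~\ref{L:cancellation} and the choice $R=\exp(\ell^3)$.

Fix $s_0\geq0$, and consider the pairs in good cells with $n\equiv s_0\pmod2$. By Lemmas~\ref{L:anatomy} and \ref{L:cell}, they form a proportion $\sigma/4+O(1/w)+o(1)$ of $\calF(H)$. Let $\mathsf P_H$ be the distribution of $s(a,c)$ on these pairs. Since $n\geq\ell^{2/5}+\kappa$ tends to infinity, we have shown that for every $m$,
\[
\sum_s\mathsf P_H(s)2^{ms}\longrightarrow\mu_m:=\sum_{s\equiv s_0\ (2)}2\pi_s2^{ms}.
\]
We have $\mu_m\ll2^{m(m+1)/2}$ with an absolute constant.

These moments determine the limit. Since each moment stays bounded, the $\mathsf P_H$ are tight, and any limit point $\mathsf P$ is supported on $s\equiv s_0\pmod2$ and has moments $\mu_m$. Consider the entire function
\[
G(x):=\prod_{\substack{s\geq0,\ s\neq s_0\\ s\equiv s_0\ (2)}}(1-2^{-s}x)=\sum_{m\geq0}\gamma_mx^m.
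\]
Its coefficients satisfy $|\gamma_m|\leq2\cdot2^{-m(m-1)}$, so $\sum_m|\gamma_m|\mu_m$ converges. By Fubini's theorem, $G(2^{s_0})\mathsf P(s_0)=\sum_m\gamma_m\mu_m$. The same holds with $2\pi_{s_0}$ in place of $\mathsf P(s_0)$, and $G(2^{s_0})\neq0$. Therefore $\mathsf P_H(s_0)\to2\pi_{s_0}$.

By Lemma~\ref{L:cell}, the pairs in $\calS$ with $\dim\Sel_2(\calE/\QQ)=s_0+1$ form a proportion $\sigma\pi_{s_0}/2+O(1/w)+o(1)$ of $\calF(H)$. This completes the proof of Theorem~\ref{T:distribution}.

\section{Proof of Theorem~\ref{T:main}}

Let $E$ be the twist of $y^2=x(x^2-x+T)$ by a nonzero integer $k_0$. The map $(a,c)\mapsto t:=a/(4b)$ from pairs to $\QQ-\{0,1/4\}$ is surjective and two-to-one. The curve $E_t$ is isomorphic to $\calE_{2k_0}(a,c)$ and isogenous to $\calE_{-4k_0}(c,a)$. The height of $t$ is $\max(|a|,4|b|)/\gcd(a,4)$. So the pairs with $t$ of height at most $H$ form a finite disjoint union of sets $\calF(H)$, for families of modulus $4$.

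Apply Theorem~\ref{T:distribution} to these families with $k=2k_0$, and to their images under $(a,c)\mapsto(c,a)$ with $k=-4k_0$. The conditions $(a,c)\in\calS$ and $(c,a)\in\calS$ exclude each other. Hence, for a set of $t$ of density $\sigma\pi_s$, the curve $E_t$ is isogenous to one of our curves $\calE$ with $\dim\Sel_2(\calE/\QQ)=s+1$. After removing a set of density $0$, neither $u$ nor $u'$ is a square, and so $\dim\calE(\QQ)[2]=1$.

The integer $s$ is then the sum of the $2^\infty$-Selmer corank of $\calE$ and the $2$-rank of its Tate--Shafarevich group modulo the maximal divisible subgroup. The second summand is even by \cite{Cas62}. So for $s\in\{0,1\}$ the corank equals $s$. The corank is an isogeny invariant and is an upper bound for the rank. Since
\[
\sigma\pi_0>0.364\cdot0.2097>0.076\qquad\text{and}\qquad\sigma\pi_1=2\sigma\pi_0>0.152,
\]
both density bounds follow. Finally, $E(\QQ(T))$ has rank $0$ by \cite{Sil83}, because infinitely many of its fibers do.

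\end{document}
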